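# On controllability of the Muskat problem with surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the periodic Muskat problem with surface tension, driven by injecting and extracting fluid in an arbitrarily small ball away from the interface. We prove *global exact controllability to trajectories in arbitrarily short time*. The result holds in every dimension, for one fluid or for two fluids with any viscosities and densities, and for data of any size in every subcritical Sobolev space. For regular data we give an explicit feedback and bound the cost of control. Without surface tension, controllability fails even for generic small data. The proof combines H. Q. Nguyen's paradifferential reduction to a third-order parabolic equation with quantitative unique continuation for harmonic functions.

## 1. Introduction

### 1.1. The Muskat problem with wells

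In a porous medium one acts on the interface between two fluids only indirectly, through wells. We ask whether this is enough to prescribe the interface exactly.

Let $d\ge1$ and $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. The interface and the fluid domains in $\mathbb T^d\times\mathbb R$ are
$$\Sigma=\{y=\eta(t,x)\},\qquad \Omega^-=\{b^-(x)<y<\eta(t,x)\},\qquad \Omega^+=\{\eta(t,x)<y<b^+(x)\}.$$
Each wall $\Gamma^\pm=\{y=b^\pm(x)\}$ is either a Lipschitz graph or absent ($b^\pm=\pm\infty$). The wells occupy a fixed open ball $\omega$ with $\overline\omega\subset\Omega^-$. The control $f(t)$ belongs to
$$U=\Big\{f\in L^2(\omega):\int_\omega f=0\Big\}$$
and is extended by zero. The velocities $u^\pm\in L^2(\Omega^\pm)$ are tangent to the walls and satisfy
$$\mu^\pm u^\pm+\nabla_{x,y}p^\pm=-\rho^\pm\mathfrak g\,e_{d+1},\qquad \operatorname{div}u^+=0,\qquad \operatorname{div}u^-=f. \tag{1.1}$$
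With $N=(-\nabla\eta,1)$, the conditions on $\Sigma$ are
$$\partial_t\eta=u^\pm\cdot N,\qquad p^--p^+=\mathfrak sH(\eta),\qquad H(\eta)=-\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}. \tag{1.2}$$
Here $\mathfrak g\ge0$, and $\mathfrak s>0$ except in Theorem 1.4. In the *two-phase problem* $\mu^\pm,\rho^\pm$ are arbitrary positive numbers. In the *one-phase problem* $\mu^+=\rho^+=p^+=0$, $\Gamma^+$ is absent and $u^+$ is discarded. We set $\mu=\mu^++\mu^-$.

### 1.2. Reformulation and main results

Let $\mathcal P^\pm\psi$ be the finite-energy harmonic function in $\Omega^\pm$ with trace $\psi$ on $\Sigma$ and zero Neumann data on $\Gamma^\pm$. The Dirichlet–Neumann operators $\Lambda^\pm(\eta)\psi=\mp N\cdot\nabla_{x,y}\mathcal P^\pm\psi|_\Sigma$ satisfy
$$\langle\Lambda^\pm\phi,\psi\rangle=\int_{\Omega^\pm}\nabla\mathcal P^\pm\phi\cdot\nabla\mathcal P^\pm\psi .$$
They are invertible on functions of mean zero. On such functions we define
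$$L(\eta)=\big(\mu^-(\Lambda^-)^{-1}+\mu^+(\Lambda^+)^{-1}\big)^{-1},\qquad J(\eta)=\mu^-(\Lambda^-)^{-1}L(\eta), \tag{1.3}$$
and we let $L$ and $J$ vanish on constants. The control operator $B(\eta)$ is defined by
$$\langle B(\eta)f,\psi\rangle=\int_\omega f\,\mathcal P^-J(\eta)\psi . \tag{1.4}$$
Thus $B(\eta)^*\psi$ is the restriction of $\mathcal P^-J\psi$ to $\omega$, minus its mean.

**Proposition 1.1 (Reformulation).** *The problem (1.1)–(1.2) is equivalent to*
$$\partial_t\eta=F(\eta)+B(\eta)f,\qquad F(\eta)=-L(\eta)k(\eta),\qquad k(\eta)=\mathfrak sH(\eta)+(\rho^--\rho^+)\mathfrak g\eta. \tag{1.5}$$

The proof is in Appendix B. Note that (1.5) conserves the mean of $\eta$.

For $s>1+\frac d2$, let $\mathcal A^s$ be the set of $\eta\in H^s(\mathbb T^d)$ such that $b^-<\eta<b^+$ and $\overline\omega\subset\Omega^-$. It is open and convex. A *solution* on a compact interval $I$ is an $\mathcal A^s$-valued element of
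$$Z^s(I)=C(I;H^s)\cap L^2(I;H^{s+\frac32})$$
that satisfies (1.5). A *free trajectory* is a solution with $f=0$.

Our first theorem is local and gives the control explicitly. The second, which is the main result, has no smallness assumption.

**Theorem 1.2 (Finite-time stabilization).** *Let $s>3+\frac d2$, $\beta>\frac12$ and $T_0\le1$. Let $\bar\eta\in C([0,T_0];H^{s+\frac32})$ be a free trajectory. There is $K>0$ with the following property. Let $0<T\le T_0$, and let $\eta_0$ have the same mean as $\bar\eta$ and satisfy $\|\eta_0-\bar\eta(0)\|_{H^s}\le e^{-2KT^{-\beta}}$. Then (1.5) with the feedback*
$$f(t)=-e^{K(T-t)^{-\beta}}B(\eta(t))^*\big(\eta(t)-\bar\eta(t)\big) \tag{1.6}$$
*has a unique solution $\eta\in Z^s([0,T])$ with $\eta(0)=\eta_0$. It satisfies*
$$\eta(T)=\bar\eta(T),\qquad \|f\|_{L^\infty(0,T;U)}\le e^{2KT^{-\beta}}\|\eta_0-\bar\eta(0)\|_{L^2}.$$

**Theorem 1.3 (Global exact controllability in any time).** *Let $d\ge1$ and $s>1+\frac d2$.*

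*(i) Let $0\le T_1<T$, let $\bar\eta\in Z^s([T_1,T])$ be a free trajectory, and let $\eta_0\in\mathcal A^s$ have the same mean as $\bar\eta$. There is $f\in L^\infty(0,T;U)$ such that (1.5) has a unique solution $\eta\in Z^s([0,T])$ with $\eta(0)=\eta_0$, and this solution satisfies*
$$\eta(T)=\bar\eta(T).$$

*(ii) Suppose that $s>3+\frac d2$, that $\bar\eta\in C([0,T_0];H^{s+3})$ is a free trajectory with $T_0\le1$, and that $\eta_0\in\mathcal A^{s+3}$ has the same mean. For each $\beta>\frac12$ there is $C$ such that, for all $0<T\le T_0$, the control in (i) can be chosen with*
$$\|f\|_{L^\infty(0,T;U)}\le\exp(CT^{-1-\beta}).$$

**Theorem 1.4 (Failure without surface tension).** *Consider the one-phase problem in infinite depth with $\mathfrak s=0$. Let $s>1+\frac d2$, $\omega\subset\{y<-a\}$ and $\rho^-\mathfrak g\,T/\mu^-<a$. Consider the mean-zero data that can be steered to $0$ in time $T$, by some $f\in L^1(0,T;U)$ and along some $\eta\in C([0,T];\mathcal A^s)$ solving (1.5). These data form a meagre subset of the mean-zero functions in $H^s$.*

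We know of no earlier exact controllability theorem for the Muskat or Hele-Shaw problem with surface tension, even near a flat interface.

The starting point is the idea of Nguyen [15]. Paralinearizing the Dirichlet–Neumann operator and the curvature gives, for interfaces of any size,
$$F(\eta_1)-F(\eta_2)=-\frac{\mathfrak s}{\mu}T_{\lambda\ell}(\eta_1-\eta_2)+\text{lower order terms}, \tag{1.7}$$
where $\lambda\ell$ is an elliptic symbol of order three. In [15] this yields well-posedness. We draw two other consequences from it.

First, frequency $\xi$ is damped at rate $|\xi|^3$, while reaching it from $\omega$ costs only about $e^{C|\xi|}$. A decay rate $\kappa$ therefore costs about $e^{C\kappa^{1/3}}$, and one can let $\kappa\to\infty$ in finite time with a bounded control. This gives Theorem 1.2.

Second, an $H^s$ estimate for (1.7) needs the forcing only in $H^{s-\frac32}$. In that norm the wells can approximate any interface velocity, uniformly for $\eta$ bounded in $H^s$. So the interface can be made to follow any path approximately, which leads to Theorem 1.3.

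**Remark 1.5.** Every equilibrium in $\mathcal A^s$ is an allowed target. In particular, a flat interface above the wells can be reached exactly, in any time, even if the heavier fluid is on top. The uncontrolled solution from $\eta_0$ need not exist up to time $T$.

**Remark 1.6.** The threshold $\beta=\frac12$ is already forced by the linearized problem. Linearize the infinitely deep one-phase problem at $\eta=0$, with $\omega\subset\{y<-a\}$ and $a>0$. Then $m_j=\int\eta\,e^{ijx_1}dx$ obeys
$$\dot m_j=-\mu^{-1}(\mathfrak sj^3+\rho^-\mathfrak gj)m_j+\int_\omega fe^{j(y+ix_1)}.$$
Steering $\cos jx_1$ to zero costs at least $ce^{aj-CTj^3}$, which is of size $e^{cT^{-1/2}}$ for a suitable $j\sim T^{-1/2}$.

**Remark 1.7.** The proofs use $L$ and $J$ only through Proposition 2.3. That proposition also holds for $L=\Lambda^-+\Lambda^+$, with $\mu=\frac12$ and $J$ the projection onto mean-zero functions. Hence Theorems 1.2 and 1.3 hold for the two-phase Mullins–Sekerka flow with a source in one phase.

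### 1.3. Prior results

Large-data well-posedness in all subcritical Sobolev spaces was proved by Nguyen–Pausader [16] without surface tension and by Nguyen [15] with it. Both use the analysis of the Dirichlet–Neumann operator by Alazard–Burq–Zuily [3]. See Chen–Hu–Nguyen [8] for recent progress towards critical regularity.

Without surface tension, Richardson [17] showed that sources act linearly on the moments of the fluid domain. Theorem 1.4 rests on this observation. Sources that keep a two-phase interface within explicit families of curves are constructed in [1]. Injection rates that limit fingering have been designed by linear stability analysis; see for instance [5].

The closest exact controllability result is due to Geshkovski–Maity [10]. They steer small data to the flat state for the two-dimensional one-phase Stefan problem with surface tension, and leave open large data and higher dimensions. Our one-phase problem with $\mathfrak g=0$ is the quasi-stationary counterpart of that model. Theorem 1.3 answers both questions for it and allows general targets. We do not treat the Stefan problem itself. For water waves, small-data exact controllability by a surface pressure was proved by Alazard–Baldi–Han-Kwan [2] and Zhu [21], also through a paradifferential reduction; see [19] for hydroelastic waves. For large deformations, Glass–Horsin [12] used Runge's theorem to move curves approximately by Euler flows.

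Several of our tools come from control theory. Weighing dissipation against the cost of unique continuation is the method of Lebeau–Robbiano [13]. Feedbacks with increasing gains are used by Coron–H.-M. Nguyen [9] and Xiang [20]. Propagation of smallness is classical [4], and its conversion into a quantitative Runge theorem by duality follows Rüland–Salo [18]. The feedback in Section 4.2 is a form of nudging [6].

Section 2 collects the elliptic estimates. Sections 3, 4 and 5 prove Theorems 1.2, 1.3 and 1.4. The appendices contain the paradifferential calculus we need and the proof of Proposition 1.1.

**Notation 1.8.** We write $\|\cdot\|_r$ and $(\cdot,\cdot)_r$ for the norm and scalar product of $H^r=H^r(\mathbb T^d)$, and $H^r_0$ for its mean-zero subspace. For $h,M>0$ let
$$\mathcal A^s_{h,M}=\big\{\eta:\ \|\eta\|_s\le M,\ \ b^-+h\le\eta\le b^+-h,\ \ \eta(x)\ge y+h\ \text{ for }(x,y)\in\omega\big\}.$$
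These sets are convex, and every compact subset of $\mathcal A^s$ lies in one of them. Constants $c,C>0$ may depend on $(s,h,M)$, on auxiliary exponents and on the fixed data of Section 1.1. We put $\delta=\frac12\min\{1,s-1-\frac d2\}$, so that $\delta=\frac12$ when $s>3+\frac d2$. A subscript $j=1,2$ on an operator or symbol means that it is evaluated at $\eta_j$.

## 2. Results on the Dirichlet–Neumann operator

In this section $s>1+\frac d2$ and $\eta,\eta_1,\eta_2\in\mathcal A^s_{h,M}$.

### 2.1. Paralinearization and contraction

Let $\lambda=\big((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}\ge|\xi|$.

**Theorem 2.1** ([3, 16]; see [15, Section 2]). *We have*
$$\|\Lambda^\pm\psi\|_{\sigma-1}\le C\|\psi\|_\sigma,\qquad \tfrac12\le\sigma\le s, \tag{2.1}$$
$$\|(\Lambda^\pm-T_\lambda)\psi\|_{\sigma-1+\delta}\le C\|\psi\|_\sigma,\qquad \tfrac12\le\sigma\le s-\tfrac12, \tag{2.2}$$
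$$\|(\Lambda_1^\pm-\Lambda^\pm_2)\psi\|_{s-\frac32}\le C\|\eta_1-\eta_2\|_s\|\psi\|_{s-\frac12}. \tag{2.3}$$

The cited papers are written on $\mathbb R^d$. As noted in [15, 16], their proofs also cover the periodic setting.

**Lemma 2.2.** *Let $a^\pm\ge0$ be constants, not both zero. For $\frac12\le\sigma\le s-\frac12+\delta$, the operator $D=a^-\Lambda^-+a^+\Lambda^+$ is an isomorphism $H^\sigma_0\to H_0^{\sigma-1}$, with uniform bounds.*

*Proof.* Boundedness is (2.1). The trace and Poincaré inequalities give $\langle Du,u\rangle\ge c\|u\|_{1/2}^2$ on $H_0^{1/2}$, which settles $\sigma=\frac12$.

Suppose that $u\in H_0^\sigma$ with $\sigma\le s-\frac12$, and that $Du\in H^{\sigma'-1}$ with $\sigma\le\sigma'\le\sigma+\delta$. By (2.2), $T_\lambda u\in H^{\sigma'-1}$. Write $u=T_{1/\lambda}T_\lambda u+(T_1-T_{1/\lambda}T_\lambda)u$. Theorem A.1 gives
$$\|u\|_{\sigma'}\le C(\|Du\|_{\sigma'-1}+\|u\|_\sigma).$$
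Finitely many such steps prove the lemma. ∎

**Proposition 2.3.** *(i) For $\frac12\le\sigma\le s-\frac12+\delta$, $J$ is an automorphism of $H^\sigma_0$ and $J^*$ is an automorphism of $H_0^{\sigma-1}$, with uniform bounds. Also $\|\psi\|_0\le C\|J\psi\|_0$ for $\psi\in H^{1/2}_0$.*

*(ii) $L$ is symmetric, and for $\frac12\le\sigma\le s-\frac12$,*
$$\|L\psi\|_{\sigma-1}+\|(L-\mu^{-1}T_\lambda)\psi\|_{\sigma-1+\delta}\le C\|\psi\|_\sigma. \tag{2.4}$$

*(iii) The operators $L:H^{s-\frac12}\to H^{s-\frac32}$ and $J^*:H_0^{s-\frac32}\to H_0^{s-\frac32}$ are Lipschitz functions of $\eta\in\mathcal A^s_{h,M}$ for the $H^s$ norm.*

*(iv) If $s>3+\frac d2$, then*
$$\|(L_1-L_2)\psi\|_{-\frac12}\le C\|\eta_1-\eta_2\|_1\|\psi\|_{s-2}. \tag{2.5}$$

*Proof.* By (1.3), $L$ is symmetric and
$$L=\Lambda^-(\mu^+\Lambda^-+\mu^-\Lambda^+)^{-1}\Lambda^+,\qquad J^*=\mu^-L(\Lambda^-)^{-1}.$$
Lemma 2.2 gives (i); the last claim there is dual to the invertibility of $J^*$ on $H^0_0$. Part (iii) follows from (2.3) and the identity $D_1^{-1}-D_2^{-1}=D_1^{-1}(D_2-D_1)D_2^{-1}$.

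Next, (1.3) gives $\Lambda^-J=\mu^-L$ and $\Lambda^+(I-J)=\mu^+L$. Adding these,
$$\mu L=\Lambda^++(\Lambda^--\Lambda^+)J,$$
and (ii) follows from (2.2).

For (iv), put $w=\eta_1-\eta_2$. We have
$$L_1-L_2=\sum_\pm\mu^\pm L_1(\Lambda_1^\pm)^{-1}(\Lambda_1^\pm-\Lambda_2^\pm)(\Lambda_2^\pm)^{-1}L_2,$$
so it suffices to prove
$$|\langle(\Lambda_1^\pm-\Lambda_2^\pm)\phi,\psi\rangle|\le C\|w\|_1\|\phi\|_{s-2}\|\psi\|_{\frac12}. \tag{2.6}$$
Fix $\chi\in C_c^\infty(-h/2,h/2)$ with $\chi(0)=1$. By subdividing the segment from $\eta_2$ to $\eta_1$, we may assume $\|\chi'\|_{L^\infty}\|w\|_{L^\infty}\le\frac12$. Then
$$\Theta(x,y)=\big(x,\ y+\chi(y-\eta_2(x))w(x)\big)$$
is a bi-Lipschitz map $\Omega_2^\pm\to\Omega_1^\pm$. It pulls the Dirichlet form back to $\int\mathbf A\nabla u\cdot\nabla v$. The matrix $\mathbf A-I$ is supported in the strip $|y-\eta_2|\le h/2$ and is bounded by $C(|w|+|\nabla w|)$.

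Take $u=\mathcal P_2^\pm\phi$ and $v=(\mathcal P_1^\pm\psi)\circ\Theta$. A harmonic extension is orthogonal, in the Dirichlet form, to functions with zero trace on $\Sigma$. Therefore
$$\langle(\Lambda_1^\pm-\Lambda_2^\pm)\phi,\psi\rangle=\int_{\Omega_2^\pm}(\mathbf A-I)\nabla u\cdot\nabla v .$$
We have $\|\nabla v\|_{L^2}\le C\|\psi\|_{1/2}$. Since $H^{s-2}\subset C^{1,\alpha}$ for some $\alpha>0$, the boundary Schauder estimate [11, Section 8.11] gives $|\nabla u|\le C\|\phi\|_{s-2}$ in the strip. This proves (2.6). ∎

### 2.2. The control operator

Let $\mathcal O=\{y>b^-(x)\}$, which does not depend on $\eta$. Let $\varphi\in L^2(\mathcal O)$ have mean zero and support in a fixed bounded set. Define its potential $Q_\varphi$ by $\nabla Q_\varphi\in L^2(\mathcal O)$, $\int_\omega Q_\varphi=0$ and
$$\int_{\mathcal O}\nabla Q_\varphi\cdot\nabla v=\int_{\mathcal O}\varphi v\qquad\text{whenever }\nabla v\in L^2(\mathcal O).$$
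The Poincaré inequality and the Lax–Milgram theorem give existence, uniqueness and
$$\|\nabla Q_\varphi\|_{L^2}\le C\|\varphi\|_{L^2},\qquad \int Q_\varphi\,\varphi'=\int\varphi\,Q_{\varphi'}. \tag{2.7}$$
For a function $Q$ that is smooth near $\Sigma$, set
$$\mathfrak b(\eta)Q=\Lambda^-(Q|_\Sigma)-N\cdot\nabla_{x,y}Q|_\Sigma .$$
Let $f\in U$. Computing $\int_{\Omega^-}\nabla Q_f\cdot\nabla\mathcal P^-\psi$ by Green's formula in both ways, we find
$$\langle\mathfrak b(\eta)Q_f,\psi\rangle=\int_\omega f\,\mathcal P^-\psi,\qquad\text{hence}\qquad B(\eta)f=J^*\mathfrak b(\eta)Q_f. \tag{2.8}$$

**Proposition 2.4.** *There is an integer $n_0=n_0(s,d)$ such that for $Q\in C_b^{n_0}(\mathbb T^d\times\mathbb R)$,*
$$\|\mathfrak b(\eta)Q\|_{s-\frac32}\le C\|Q\|_{C^{n_0}}. \tag{2.9}$$
*Moreover,*
$$\|B(\eta)f\|_{s-\frac32}\le C\|f\|_U,\qquad \|(B_1-B_2)f\|_{s-\frac32}\le C\|\eta_1-\eta_2\|_s\|f\|_U. \tag{2.10}$$

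*Proof.* The composition estimate in Theorem A.2 bounds $Q|_\Sigma$ and $\nabla Q|_\Sigma$ in $H^s$ by $C\|Q\|_{C^{n_0}}$. Applied to $\partial_yQ$ and $\partial_y\nabla Q$, it shows that these traces are Lipschitz in $\eta$. By (2.1) and (2.3) we obtain (2.9) and the corresponding Lipschitz bound.

The graphs in $\mathcal A^s_{h,M}$ lie in a bounded set at positive distance from $\omega\cup\Gamma^-$. Near this set $Q_f$ is harmonic, so a fixed cutoff of $Q_f$ has $C^{n_0}$ norm at most $C\|f\|_U$. Now use (2.8) and Proposition 2.3. ∎

### 2.3. Propagation of smallness

**Lemma 2.5.** *Let $s>3+\frac d2$ and $p\ge1$. There are $z_0\in(0,\frac12)$ and $C$ such that the following holds. If $\Phi$ is harmonic in $\Omega^-$, $\int_\omega\Phi=0$ and $0<z\le z_0$, then*
$$\sup_x|\Phi(x,\eta(x)-z)|\le z^p\|\nabla\Phi\|_{L^2(\Omega^-)}+z^{-C/z}\|\Phi\|_{L^2(\omega)}. \tag{2.11}$$

*Proof.* Let $\Omega'=\Omega^-\cap\{y>-R_0\}$ with $R_0$ large and fixed. Put $E=\|\Phi\|_{L^2(\Omega')}$ and $\epsilon=\|\Phi\|_{L^2(\omega)}\le E$. The domains $\Omega'$ are uniformly bi-Lipschitz to a slab, so $E\le C\|\nabla\Phi\|_{L^2}$. We may assume $0<E<\infty$.

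For a harmonic function on a ball $B_R$, expansion in spherical harmonics gives $\int_{B_r}\Phi^2=\sum_ja_jr^{2j+d+1}$ with $a_j\ge0$. The logarithm of this sum is convex in $\log r$. Since $\log(R/r)/\log2\ge1-r/R$, it follows that
$$\|\Phi\|_{L^2(B_r)}\le\|\Phi\|_{L^2(B_{R/2})}^{1-r/R}\|\Phi\|_{L^2(B_R)}^{r/R},\qquad R/2\le r\le R. \tag{2.12}$$

The function $\eta$ is bounded in $C^2$. Hence there is a uniform $R>0$ such that the ball $B_R(Z_x)$, with $Z_x=(x,\eta(x))-RN/|N|$, lies in $\{\eta-h/2<y<\eta\}$.

Any point of $B_{R/2}(Z_x)$ can be joined to the center of $\omega$ by descending to the graph of $\eta-h/2$, following that graph, and descending again. This path has length at most $C$ and stays at distance at least $c$ from $\partial\Omega'$. Apply (2.12), with ratio of radii $3/4$, along a chain of boundedly many small balls on the path. Covering $B_{R/2}(Z_x)$ by such balls gives
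$$\|\Phi\|_{L^2(B_{R/2}(Z_x))}\le C(\epsilon/E)^cE. \tag{2.13}$$

Let $X=(x,\eta(x)-z)$. Then $|X-Z_x|^2=R^2-2Rz/|N|+z^2$, so $B_{cz}(X)\subset B_{R-cz}(Z_x)$ for small $z$. The mean value property, (2.12) and (2.13) yield
$$|\Phi(X)|\le Cz^{-\frac{d+1}2}(\epsilon/E)^{cz}E .$$
For $\tau\in(0,1)$ we have $(\epsilon/E)^{cz}E\le\tau E+\tau^{-1/(cz)}\epsilon$, as one sees by comparing $(\epsilon/E)^{cz}$ with $\tau$. Taking $\tau=z^{p+d+1}$ proves (2.11). ∎

## 3. Proof of Theorem 1.2

### 3.1. Paradifferential reduction

Estimates (3.1) and (3.2) below are a form of the reduction in [15]. We include their proof because we also need the $L^2$ version (3.3).

**Proposition 3.1.** *Let $s>1+\frac d2$ and $\eta_1,\eta_2\in\mathcal A^s_{h,M}\cap H^{s+\frac32}$. Set $w=\eta_1-\eta_2$ and $\mathcal N=1+\|\eta_1\|_{s+\frac32}+\|\eta_2\|_{s+\frac32}$. There is a symbol $\ell\ge c|\xi|^2$, uniformly bounded in $\Gamma^2_\delta$, such that*
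$$\Big\|F(\eta_1)-F(\eta_2)+\frac{\mathfrak s}\mu T_{\lambda_1\ell}w\Big\|_{s-\frac32}\le C\big(\|w\|_{s+\frac32-\delta}+\mathcal N\|w\|_s\big). \tag{3.1}$$
*Consequently,*
$$(F(\eta_1)-F(\eta_2),w)_s\le-c\|w\|^2_{s+\frac32}+C\mathcal N^2\|w\|_s^2. \tag{3.2}$$
*If $s>3+\frac d2$, there is $c_0\in(0,1]$ such that*
$$(F(\eta_1)-F(\eta_2),w)_0\le-c_0\|w\|^2_{\frac32}+C\|w\|_0^2. \tag{3.3}$$

*Proof.* We have $H(\eta_1)-H(\eta_2)=-\operatorname{div}(\mathbf m\nabla w)$, where
$$\mathbf m=\int_0^1\frac{(1+|q_\tau|^2)I-q_\tau\otimes q_\tau}{(1+|q_\tau|^2)^{3/2}}\,d\tau,\qquad q_\tau=\nabla\eta_2+\tau\nabla w .$$
This matrix satisfies $\mathbf m\ge cI$, $\|\mathbf m\|_{s-1}\le C$ and $\|\mathbf m\|_{s+1/2}\le C\mathcal N$. Let $\ell=\mathbf m\xi\cdot\xi$ and
$$e=k(\eta_1)-k(\eta_2)-\mathfrak sT_\ell w .$$
By Theorem A.1, $\operatorname{div}T_{\mathbf m}\nabla+T_\ell$ has order $2-\delta$. By (A.2), $\|(\mathbf m-T_{\mathbf m})\nabla w\|_{s+1/2}\le C\mathcal N\|w\|_s$. Hence $\|e\|_{s-1/2}$ is bounded by the right side of (3.1).

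Now write
$$F(\eta_1)-F(\eta_2)=-\mathfrak sL_1T_\ell w-L_1e-(L_1-L_2)k(\eta_2).$$
The last two terms obey the bound in (3.1), by Proposition 2.3 (ii), (iii) and $\|k(\eta_2)\|_{s-1/2}\le C\mathcal N$. For the first term, (2.4) with $\sigma=s-\frac12-\delta$ and Theorem A.1 give
$$\|L_1T_\ell w-\mu^{-1}T_{\lambda_1\ell}w\|_{s-\frac32}\le C\|w\|_{s+\frac32-\delta}.$$
This proves (3.1). Estimate (3.2) follows from Gårding's inequality (A.1), interpolation and Young's inequality.

Let $s>3+\frac d2$, so that $\delta=\frac12$. By (A.3), $\|(\mathbf m-T_{\mathbf m})\nabla w\|_{1/2}\le C\|w\|_1$, and thus $\|e\|_{-1/2}\le C\|w\|_1$. Since $L_1$ is symmetric,
$$(F(\eta_1)-F(\eta_2),w)_0=-\langle\mathfrak sT_\ell w+e,L_1w\rangle-\langle(L_1-L_2)k(\eta_2),w\rangle .$$
By (2.5) the last term is at most $C\|w\|_1\|w\|_{1/2}$ in absolute value. By (2.4),
$$\|L_1w\|_{\frac12}\le C\|w\|_{\frac32},\qquad \|(L_1-\mu^{-1}T_{\lambda_1})w\|_{\frac12}\le C\|w\|_1.$$
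Finally $T_{\lambda_1}^*T_\ell-T_{\lambda_1\ell}$ has order $\frac52$. Therefore
$$(F(\eta_1)-F(\eta_2),w)_0\le-\frac{\mathfrak s}\mu(T_{\lambda_1\ell}w,w)_0+C\|w\|_1\|w\|_{\frac32},$$
and (3.3) follows from (A.1) and interpolation. ∎

### 3.2. A priori estimates and construction of solutions

Let $s>1+\frac d2$. Consider a reference path $\zeta\in C([0,T];H^{s+\frac32})$ with values in $\mathcal A^s_{2h,M-1}$ and with $\partial_t\zeta\in L^\infty(0,T;H_0^{s-\frac32})$. Its residual is
$$r=F(\zeta)-\partial_t\zeta .$$
Let $\Pi_n$ be the projection onto frequencies $|\xi|\le n$, and let $w_0\in H^s_0$. We look for $\eta=\zeta+w$ through the ordinary differential equations
$$\partial_tw_n=\Pi_n\big[F(\zeta+w_n)-F(\zeta)+B(\zeta+w_n)f_n+r\big],\qquad w_n(0)=\Pi_nw_0. \tag{3.4}$$
In each application $f_n$ is a function of $(t,w_n)$, continuous for $t<T$ and locally Lipschitz in $w_n$. Each $w_n$ has mean zero.

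**Lemma 3.2.** *There is $\varepsilon_0=\varepsilon_0(s,h,M)\in(0,1)$ such that, as long as $\|w_n\|_s\le\varepsilon_0$, we have $\zeta+w_n\in\mathcal A^s_{h,M}$ and*
$$\frac12\frac d{dt}\|w_n\|_s^2+c\|w_n\|_{s+\frac32}^2\le C\big(1+\|\zeta\|^2_{s+\frac32}\big)\|w_n\|_s^2+\big(B(\zeta+w_n)f_n+r,w_n\big)_s. \tag{3.5}$$
*Suppose that $\|w_n\|_s\le\varepsilon_0$ on $[0,T)$ for all $n$, and that $(f_n)$ is bounded in $L^\infty(0,T;U)$. Then along a subsequence $f_n$ converges weak-star to some $f$, and $w_n\to w$ in $C([0,T];H^{s'})$ for all $s'<s$. The function $\eta=\zeta+w$ belongs to $Z^s([0,T])$ and solves (1.5).*

*Proof.* Apply (3.2) with $\mathcal N\le1+2\|\zeta\|_{s+3/2}+\|w_n\|_{s+3/2}$. For small $\varepsilon_0$ the term $C\|w_n\|_s^2\|w_n\|_{s+3/2}^2$ is absorbed, which gives (3.5).

Under the further assumptions, (3.5) and (2.10) bound $w_n$ in $L^\infty H^s\cap L^2H^{s+3/2}$. Then (3.1) bounds $\partial_tw_n$ in $L^2H^{s-3/2}$. By the Aubin–Lions lemma a subsequence converges in $Z^{s'}([0,T])$ for every $s'<s$. Estimates (3.1) and (2.10), used at a level $s'\in(1+\frac d2,s)$, allow us to pass to the limit in (3.4). Finally, $w\in L^2H^{s+3/2}\cap H^1H^{s-3/2}\subset C([0,T];H^s)$. ∎

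**Corollary 3.3.** *Let $s>1+\frac d2$.*

*(i) Let $\eta_1,\eta_2\in Z^s$ be solutions with the same initial value and with bounded controls satisfying $\|f_1-f_2\|_U\le C\|\eta_1-\eta_2\|_s$. Then $\eta_1=\eta_2$.*

*(ii) Every $\eta_0\in\mathcal A^s$ is the initial value of a free trajectory in $Z^s$.*

*(iii) For every free trajectory on an interval $I$ and every $m$, there is a subinterval $I'\subset I$ of positive length on which it belongs to $C(I';H^m)$.*

Part (ii), and part (i) for $f=0$, are due to [15].

*Proof.* For $w=\eta_1-\eta_2$, estimates (3.2) and (2.10) give $\frac d{dt}\|w\|_s^2\le C\mathcal N^2\|w\|_s^2$. Since $\mathcal N\in L^2_t$, this proves (i).

For (ii), choose $h,M$ with $\eta_0\in\mathcal A^s_{3h,M-2}$. Let $\zeta=\Pi_j\eta_0$, with $j$ so large that $\zeta\in\mathcal A^s_{2h,M-1}$ and $\|\eta_0-\zeta\|_s\le\varepsilon_0/2$. With $f_n=0$, (3.5) keeps $\|w_n\|_s\le\varepsilon_0$ for a time independent of $n$, and Lemma 3.2 applies.

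For (iii), pick an interior time at which the trajectory lies in $H^{s+3/2}$. By (ii) and (i), it belongs to $Z^{s+3/2}$ on a short interval starting there. Repeat this finitely many times. ∎

### 3.3. A spectral inequality

**Proposition 3.4.** *Let $s>3+\frac d2$ and $\theta>\frac13$. There is $C_1$ such that for all $\eta\in\mathcal A^s_{h,M}$, $\psi\in H_0^{3/2}$ and $\kappa\ge1$,*
$$\kappa\|\psi\|_0^2\le\|\psi\|_{\frac32}^2+e^{C_1\kappa^\theta}\|B(\eta)^*\psi\|_U^2. \tag{3.6}$$

*Proof.* Let $\Phi=\mathcal P^-J\psi-m$, where the constant $m$ is chosen so that $\int_\omega\Phi=0$. Then $\Phi|_\omega=B^*\psi$ and $\|\nabla\Phi\|_{L^2}\le C\|\psi\|_{1/2}$. Moreover
$$J\psi(x)-m=\Phi(x,\eta(x)-z)+\int_{-z}^0\partial_y\Phi(x,\eta(x)+y)\,dy .$$
Since $J\psi$ has mean zero, Proposition 2.3 (i) and Lemma 2.5 with $p=1$ give
$$\|\psi\|_0\le C\|J\psi-m\|_0\le Cz^{\frac12}\|\psi\|_{\frac12}+z^{-C/z}\|B^*\psi\|_U .$$
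Insert $\|\psi\|_{1/2}\le\|\psi\|_0^{2/3}\|\psi\|_{3/2}^{1/3}$ and use Young's inequality. We obtain
$$\|\psi\|_0^2\le Cz^3\|\psi\|^2_{\frac32}+z^{-C/z}\|B^*\psi\|_U^2.$$
The choice $z=c\kappa^{-1/3}$ proves (3.6). ∎

### 3.4. Proof of Theorem 1.2

Take $\zeta=\bar\eta$, so that $r=0$, and $w_0=\eta_0-\bar\eta(0)$. In (3.4) let
$$f_n=-\gamma(t)B(\bar\eta+w_n)^*w_n,\qquad \gamma(t)=e^{K(T-t)^{-\beta}}.$$
Set $\theta=\frac\beta{1+\beta}\in(\frac13,1)$ and $\kappa(t)=(K/C_1)^{1/\theta}(T-t)^{-1-\beta}$. Then $e^{C_1\kappa^\theta}=\gamma$, and $\kappa\ge1$ if $K\ge C_1$.

While $\|w_n\|_s\le\varepsilon_0$, estimates (3.3) and (3.6) give
$$\frac12\frac d{dt}\|w_n\|_0^2\le-c_0\|w_n\|_{\frac32}^2-\gamma\|B(\bar\eta+w_n)^*w_n\|_U^2+C\|w_n\|_0^2\le(C-c_0\kappa)\|w_n\|_0^2 .$$
Because $1/\theta>1$ and $T\le1$, for large $K$ we have
$$c_0\kappa-C\ge2K\beta(T-t)^{-1-\beta}=2\gamma'/\gamma.$$
By (2.10), $B^*:L^2\to U$ is bounded. Hence
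$$\|w_n(t)\|_0\le\frac{\gamma(0)^2}{\gamma(t)^2}\|w_0\|_0,\qquad \|f_n(t)\|_U\le C\gamma(0)\|w_0\|_0. \tag{3.7}$$

Now (3.5), (2.10) and Grönwall's inequality yield
$$\|w_n(t)\|_s\le C\gamma(0)\|w_0\|_s\le C\gamma(0)^{-1}\le Ce^{-K},$$
with $C$ independent of $K$, $T$ and $n$. For large $K$ the right side is at most $\varepsilon_0/2$. So $w_n$ exists on $[0,T)$ and these bounds hold there.

Lemma 3.2 provides a solution on $[0,T]$. The relation (1.6) passes to the limit by (2.10) at a level $s'<s$. By (3.7), $w(T)=0$, and the bound on $f$ holds once $e^K\ge C$. Uniqueness follows from Corollary 3.3 (i) on each $[0,T']$ with $T'<T$. ∎

The constant $K$ depends on $\bar\eta$ only through $h$ and $\sup_t\|\bar\eta\|_{s+3/2}$. The same $K$ therefore works on every subinterval of $[0,T_0]$.

## 4. Proof of Theorem 1.3

For large data, (3.7) no longer controls the $H^s$ norm. We therefore construct a second feedback, which is more expensive but dissipative in $H^s$. In Sections 4.1 and 4.2 we assume $s>3+\frac d2$.

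### 4.1. An approximate right inverse of $B(\eta)$

**Proposition 4.1.** *There are $z_0,C>0$ such that, for $0<z\le z_0$ and $\eta\in\mathcal A^s_{h,M}$, there is a linear operator $R_z(\eta):H_0^{s-1}\to U$ with*
$$\|B(\eta)R_z(\eta)v-v\|_{s-\frac32}\le Cz^{\frac12}\|v\|_{s-1},\qquad \|R_z(\eta)v\|_U\le z^{-C/z}\|v\|_{s-1}. \tag{4.1}$$
*For fixed $z$, it is Lipschitz in $\eta$ for the $H^s$ norm.*

*Proof.* In Steps 1 and 2, $\eta$ and $v$ are smooth, but the constants depend only on $(s,h,M)$.

Let $\Lambda_\infty$ and $\mathcal P_\infty$ denote $\Lambda^+$ and $\mathcal P^+$ with the upper wall removed. Define $\phi$ by
$$J^*(\Lambda^-+\Lambda_\infty)\phi=v. \tag{4.2}$$
By Lemma 2.2 and Proposition 2.3 (i), $\phi$ is smooth and $\|\phi\|_s\le C\|v\|_{s-1}$.

*Step 1: moving the source below the interface.* The function $V_z(x,y)=(\mathcal P_\infty\phi)(x,y+z)$ is harmonic in $\{y>\eta-z\}$. Let $u(z)=V_z|_\Sigma$. Above $\Sigma$ we have $V_z=\mathcal P_\infty u(z)$, so $N\cdot\nabla V_z|_\Sigma=-\Lambda_\infty u(z)$. It follows that
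$$\mathfrak b(\eta)V_z=(\Lambda^-+\Lambda_\infty)u(z). \tag{4.3}$$
The same identity and the chain rule give
$$\partial_zu+Au=0,\qquad Au=\alpha(\Lambda_\infty u-\nabla\eta\cdot\nabla u),\qquad \alpha=(1+|\nabla\eta|^2)^{-1}.$$
Let $a=\alpha(\lambda-i\nabla\eta\cdot\xi)$, so that $\operatorname{Re}a\ge c|\xi|$. By (2.2), Theorem A.1 and (A.2),
$$\|(A-T_a)e\|_{s-1}\le C\|e\|_{s-\frac12}\qquad\text{for all }e\in H^s.$$
Here we used $\delta=\frac12$ and $H^{s-3/2}\subset L^\infty$. Gårding's inequality then gives
$$(Ae,e)_{s-\frac12}\ge c\|e\|_s^2-C\|e\|_{s-\frac12}^2.$$

The difference $e=u-\phi$ solves $\partial_ze+Ae=-A\phi$ with $e(0)=0$, and $\|A\phi\|_{s-1}\le C\|\phi\|_s$. Therefore
$$\frac d{dz}\|e\|_{s-\frac12}^2\le C\|e\|_{s-\frac12}^2+C\|\phi\|_s^2 .$$
For $z\le1$ we conclude that
$$\|u(z)-\phi\|_{s-\frac12}\le Cz^{\frac12}\|\phi\|_s. \tag{4.4}$$

*Step 2: moving the source into $\omega$.* Let $\chi$ be smooth, equal to $0$ on $(-\infty,-\frac34]$ and to $1$ on $[-\frac12,\infty)$. Put
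$$W=\chi\Big(\frac{y-\eta(x)}z\Big)V_z,\qquad g=-\Delta W,\qquad S=\{|y-\eta(x)|<z/4\}.$$
Then $g$ is supported in $\{-\frac{3z}4\le y-\eta\le-\frac z2\}$, and $\|g\|_{L^1}\le Cz^{-2}\|\phi\|_s$. Since $\nabla W$ decays exponentially as $y\to+\infty$, $g$ has mean zero and $Q_g-W$ is constant.

Let $\varphi\in L^2(S)$ have mean zero. Its potential $Q_\varphi$ is harmonic below the graph of $\eta-z/4$. Apply Lemma 2.5 to that graph, at depths between $z/4$ and $z/2$. Together with (2.7) this gives
$$\Big|\int_SV_z\varphi\Big|=\Big|\int g\,Q_\varphi\Big|\le\Big(Cz^{p-2}\|\varphi\|_{L^2(S)}+z^{-C/z}\|Q_\varphi\|_{L^2(\omega)}\Big)\|\phi\|_s .$$
By the Hahn–Banach theorem, the functional $(\varphi,Q_\varphi|_\omega)\mapsto\int_SV_z\varphi$ extends to $L^2(S)\times U$ with the same bound. So there are $G\in L^2(S)$ and $f\in U$ such that
$$\|G\|_{L^2(S)}\le Cz^{p-2}\|\phi\|_s,\qquad \|f\|_U\le z^{-C/z}\|\phi\|_s,$$
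$$\int_SV_z\varphi=\int_SG\varphi+\int_\omega fQ_\varphi=\int_S(G+Q_f)\varphi .$$
Thus $V_z-Q_f-G$ is constant on $S$. In particular $G$ is harmonic in $S$.

By interior estimates and a smooth cutoff at scale $z$, $G$ agrees near $\Sigma$ with a function whose $C^{n_0}$ norm is at most $Cz^{p-2-n_0-\frac{d+1}2}\|\phi\|_s$. Fix $p=n_0+d+4$. Then (2.9) gives
$$\|\mathfrak b(\eta)(V_z-Q_f)\|_{s-\frac32}\le Cz\|\phi\|_s.$$
Combining this with (2.8) and (4.2)–(4.4), we get, for some $C_2$,
$$\|B(\eta)f-v\|_{s-\frac32}\le Cz^{\frac12}\|v\|_{s-1},\qquad \|f\|_U\le z^{-C_2/z}\|v\|_{s-1}. \tag{4.5}$$

*Step 3: choice of $R_z$.* For general $(\eta,v)$, approximate in $H^s\times H_0^{s-1}$ by smooth pairs and take a weak limit of the corresponding controls. By (2.10), the limit satisfies (4.5).

Define $R_z(\eta)v$ as the minimizer over $f\in U$ of
$$\|B(\eta)f-v\|_{s-\frac32}^2+\varepsilon\|f\|_U^2,\qquad \varepsilon=z^{1+2C_2/z}.$$
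By (4.5) the minimum is at most $Cz\|v\|_{s-1}^2$, which gives (4.1). Explicitly, $R_z=(\varepsilon+B^\dagger B)^{-1}B^\dagger$, where $B^\dagger$ is the Hilbert adjoint of $B:U\to H_0^{s-3/2}$. It is Lipschitz in $\eta$ by (2.10). ∎

### 4.2. Tracking an arbitrary path

**Proposition 4.2.** *There are $\kappa_0\ge2$ and $C$, depending only on $(s,h,M)$, with the following property. Let $\zeta\in C([0,T];\mathcal A^{s+3}_{2h,M-1})$ satisfy $\partial_t\zeta\in L^\infty(0,T;H_0^s)$, and let $r=F(\zeta)-\partial_t\zeta$. For every $\kappa\ge\kappa_0(1+\|r\|_{L^\infty H^s})$ there are a control $f$ and a solution $\eta\in Z^s([0,T])$ with*
$$\|\eta(t)-\zeta(t)\|_s\le\int_0^te^{-\kappa(t-t')/2}\|r(t')\|_s\,dt',\qquad \|f\|_{L^\infty(0,T;U)}\le\kappa^{C\kappa}. \tag{4.6}$$

*Proof.* By (2.4) at level $s+3$ we have $\|F(\zeta)\|_s\le C$, so $r\in L^\infty H^s$. In (3.4) take $w_0=0$ and
$$f_n=-\kappa R_z(\zeta+w_n)w_n .$$
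While $\|w_n\|_s\le\varepsilon_0$, estimate (4.1) gives
$$(B(\zeta+w_n)f_n,w_n)_s\le-\kappa\|w_n\|_s^2+C\kappa z^{\frac12}\|w_n\|_s\|w_n\|_{s+\frac32}.$$
Insert this in (3.5) and absorb the last factor by Young's inequality:
$$\frac12\frac d{dt}\|w_n\|_s^2\le(C+C\kappa^2z-\kappa)\|w_n\|_s^2+\|r\|_s\|w_n\|_s .$$
Choose $z=c/\kappa$ with $c$ small, and then $\kappa_0$ large. The coefficient in parentheses is then at most $-\kappa/2$, so $w_n$ satisfies the first bound in (4.6).

In particular $\|w_n\|_s\le2/\kappa_0\le\varepsilon_0/2$, and $w_n$ exists on $[0,T]$. By (4.1), $\|f_n\|_U\le\kappa z^{-C/z}\le\kappa^{C\kappa}$. Lemma 3.2 and weak lower semicontinuity complete the proof. ∎

### 4.3. Proof of Theorem 1.3

(i) Let $s_1=\max\{s,4+\frac d2\}$. By Corollary 3.3 (iii), there is an interval $[t_1,t_2]\subset(T_1,T)$, of positive length at most one, on which $\bar\eta\in C([t_1,t_2];H^{s_1+3})$. We build the control in four stages.

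1. Start from $\eta_0$ with $f=0$. By Corollary 3.3 (ii) and (iii), the solution exists up to some time $t_0\in(0,t_1)$ at which $\eta(t_0)\in\mathcal A^{s_1+3}$.

2. On $[t_0,t_1]$, let $\zeta$ be the affine path from $\eta(t_0)$ to $\bar\eta(t_1)$. It has constant mean and, by convexity, stays in $\mathcal A^{s_1+3}$. Proposition 4.2 at level $s_1$ gives a control for which $\|\eta(t_1)-\bar\eta(t_1)\|_{s_1}\le C/\kappa$.

3. For large $\kappa$, Theorem 1.2 applies on $[t_1,t_2]$ at level $s_1$. It gives $\eta(t_2)=\bar\eta(t_2)$.

4. On $[t_2,T]$, take $f=0$ and $\eta=\bar\eta$.

The resulting control is bounded and the solution belongs to $Z^s([0,T])$. It is unique by Corollary 3.3 (i).

(ii) Fix $\beta'\in(\frac12,\beta)$, and let $K$ be the constant of Theorem 1.2 for $\beta'$. On $[0,2T/3]$ set
$$\zeta(t)=\bar\eta(t)+(1-3t/T)_+\big(\eta_0-\bar\eta(t)\big).$$
This path lies in a set $\mathcal A^{s+3}_{2h,M-1}$ that does not depend on $T$. Its residual satisfies $\|r\|_s\le C/T$ and vanishes for $t>T/3$.

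Apply Proposition 4.2 with $\kappa=C_3T^{-1-\beta'}$. If $C_3$ is large, independently of $T$, the condition on $\kappa$ holds and
$$\|(\eta-\bar\eta)(2T/3)\|_s\le\frac C{\kappa T}e^{-\kappa T/6}\le e^{-2K(T/3)^{-\beta'}}.$$
This stage costs at most $\kappa^{C\kappa}\le\exp(CT^{-1-\beta})$. Theorem 1.2 on $[2T/3,T]$ then gives $\eta(T)=\bar\eta(T)$ with $\|f\|_U\le1$. ∎

## 5. Proof of Theorem 1.4

Let $V=\rho^-\mathfrak g/\mu^-$. The equation is $\partial_t\eta=-V\Lambda^-\eta+B(\eta)f$, and $\langle Bf,\psi\rangle=\int_\omega f\,\mathcal P^-\psi$. For integers $j\ge1$ set
$$\Phi_j=e^{j(y+ix_1)},\qquad \psi_j=\Phi_j|_\Sigma,\qquad M_j(\eta)=\int_{\mathbb T^d}\psi_j\,dx .$$
Then $\mathcal P^-\psi_j=\Phi_j$ and $\Lambda^-\psi_j=-i\partial_1\psi_j$. Since $\partial_1\psi_j=j(\partial_1\eta+i)\psi_j$ has mean zero,
$$\int\eta\,\Lambda^-\psi_j=i\int\psi_j\,\partial_1\eta=M_j .$$
Therefore
$$\frac d{dt}M_j=j\int\psi_j\,\partial_t\eta=-VjM_j+j\int_\omega f\,\Phi_j .$$
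If $\eta(T)=0$, then $M_j(\eta(T))=0$, and so
$$|M_j(\eta_0)|\le Cje^{-j(a-VT)}\|f\|_{L^1(0,T;U)}.$$
With $\nu=(a-VT)/2>0$, every controllable datum thus lies in one of the closed sets
$$E_n=\{\eta_0\in H_0^s:\ |M_j(\eta_0)|\le ne^{-\nu j}\ \text{ for all }j\ge1\},\qquad n\in\mathbb N .$$

It remains to show that $E_n$ has empty interior. Let $\eta_0\in E_n$ attain its maximum at $x^*$. Then $\eta_0(x^*)\ge0$ and $\nabla\eta_0(x^*)=0$.

Choose a real $\chi\in C_c^\infty(B_1)$ with $\int\chi=0$ and $c_\chi=\int\chi(x)e^{ix_1}dx\ne0$. Put $\varphi_j=j^{-s-1}\chi(j(x-x^*))$, so that $\varphi_j\to0$ in $H_0^s$. Since $\eta_0\in C^1$, rescaling gives
$$M_j(\eta_0+\varphi_j)-M_j(\eta_0)=j^{-s-d}e^{j(\eta_0(x^*)+ix_1^*)}\big(c_\chi+o(1)\big).$$
For large $j$ the modulus of this difference exceeds $2ne^{-\nu j}$. Hence $\eta_0+\varphi_j\notin E_n$. ∎

## Appendix A. A review of paradifferential calculus

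For $0<\delta<1$, let $\Gamma^m_\delta$ be the class of symbols $a(x,\xi)$, smooth in $\xi\neq0$, such that $\|\partial_\xi^\alpha a(\cdot,\xi)\|_{C^\delta}\le C_\alpha|\xi|^{m-|\alpha|}$ for $|\xi|\ge\frac12$. Bony's operator is defined by
$$\widehat{T_au}(\xi)=\sum_{\xi'\ne0}\chi(\xi-\xi',\xi')\,\widehat a(\xi-\xi',\xi')\,\widehat u(\xi'),$$
where $\chi(\theta,\xi')$ is the usual even cutoff to $|\theta|\ll|\xi'|$. Thus $T_{i\xi_j}=\partial_j$, and $T_1$ removes the mean.

An operator has *order $m$* if it maps $H^r$ to $H^{r-m}$ for all $r$. The symbols in this paper are homogeneous in $\xi$ and are smooth functions of slopes in $H^{s-1}\subset C^\delta$. Their seminorms are therefore bounded on $\mathcal A^s_{h,M}$. The following results can be found in [7, 14].

**Theorem A.1.** *Let $a\in\Gamma_\delta^m$ and $b\in\Gamma_\delta^{m'}$. The operators $T_a$, $T_aT_b-T_{ab}$ and $T_a^*-T_{\bar a}$ have orders $m$, $m+m'-\delta$ and $m-\delta$ respectively. Their norms are controlled by finitely many seminorms. If $m>0$ and $\operatorname{Re}a\ge c|\xi|^m$, then for every $r$,*
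$$\operatorname{Re}(T_au,u)_r\ge c'\|u\|_{r+\frac m2}^2-C\|u\|_r^2. \tag{A.1}$$

**Theorem A.2.** *For $r>0$ and $r'>r+\frac d2$,*
$$\|au-T_au\|_r\le C\|a\|_r\|u\|_{L^\infty}, \tag{A.2}$$
$$\|au-T_au\|_r\le C\|a\|_{r'}\|u\|_0. \tag{A.3}$$
*Moreover, for a sufficiently large integer $n=n(r,d)$,*
$$\|G(\cdot,u(\cdot))\|_r\le C(\|u\|_{L^\infty})\|G\|_{C^n}(1+\|u\|_r).$$

## Appendix B. Proof of Proposition 1.1

Let $q^\pm=p^\pm+\rho^\pm\mathfrak gy$ and $\phi^\pm=q^\pm|_\Sigma$. By (1.1), $\mu^\pm u^\pm=-\nabla q^\pm$ and
$$q^+=\mathcal P^+\phi^+,\qquad q^-=\mu^-Q_f+\mathcal P^-\big(\phi^--\mu^-Q_f|_\Sigma\big). \tag{B.1}$$
The interface conditions (1.2) become
$$\mu^+\partial_t\eta=\Lambda^+\phi^+,\qquad \mu^-\big(\partial_t\eta-\mathfrak b(\eta)Q_f\big)=-\Lambda^-\phi^-,\qquad \phi^--\phi^+=k(\eta). \tag{B.2}$$
In the one-phase problem the first equation is trivial. Eliminating $\phi^\pm$ gives, modulo constants,
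$$L^{-1}\partial_t\eta=-k(\eta)+\mu^-(\Lambda^-)^{-1}\mathfrak b(\eta)Q_f .$$
Applying $L$ and using (2.8), we obtain (1.5).

Conversely, let $\eta$ solve (1.5). Set $\phi^+=\mu^+(\Lambda^+)^{-1}\partial_t\eta$ and $\phi^-=\phi^++k(\eta)$. Then (B.2) holds, and (B.1) defines a solution of (1.1)–(1.2). ∎
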